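\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Enc}{Enc}
\DeclareMathOperator{\van}{van}

\begin{document}

\title{Nested Label Cover and optimal hardness for\\ basic $k$-spanner with large stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The greedy algorithm approximates the basic $k$-spanner problem within $O(\gamma(n,k))$, where $n\cdot\gamma(n,k)$ is the largest number of edges in an $n$-vertex graph of girth greater than $k+1$. We prove that this is optimal \emph{up to a constant factor} for all $k\ge C\log\log n$, unless $NP\subseteq P/poly$. Assuming only $NP\not\subseteq BPP$, we obtain hardness $\Omega(n^{4/(3k)})$ in the same range, and $2^{\Omega((\log n)^{1-C/k}/k)}$ for smaller $k\ge C$. The previous lower bound, due to Dinitz, Kortsarz and Raz, was $2^{(\log^{1-\epsilon}n)/k}$ for constant $\epsilon>0$, assuming $NP\not\subseteq BPTIME(2^{polylog(n)})$. Under nonuniform Gap-ETH we also show that greedy is optimal among algorithms with running time $n^a$ as soon as $k\ge C\log a$, which includes constant stretch. The proof has two parts. We arrange the queries of a low-error PCP along a path, and we plant many copies of the resulting instance among the edges of an arbitrary graph of large girth.
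\end{abstract}

\section{Introduction}

Every graph has a $k$-spanner of girth greater than $k+1$, and a greedy algorithm finds one. This algorithm makes no attempt to exploit a very sparse spanner when the input has one. In this paper we show that, once $k$ is moderately large, no efficient algorithm can do so in the worst case. Graphs that have a $k$-spanner with $O(n)$ edges are hard to tell apart from graphs whose sparsest $k$-spanner is, up to a constant factor, as dense as the girth bound allows. The proof does not require knowing the value of that bound, which is a long-standing open problem.

\subsection{Label Cover and its nested variant}\label{sec:nested}

A test in Label Cover checks one relation between the labels of two variables. Reductions to spanners use the version in which each variable receives a short list of labels, known as Min-Rep~\cite{Kor}. We extend it so that a test checks a path of relations.

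A \emph{nested instance} of depth $t$ has left variables in levels $U_1,\dots,U_t$ and right variables in levels $W_1,\dots,W_t$, with $|U_i|\le|U_{i+1}|$ and $|W_i|\le|W_{i+1}|$. All variables use an alphabet of size $S$. Each variable of level $i\ge2$ has a parent of level $i-1$ on the same side, and a relation between its label and the label of that parent. There is also a probability distribution on a set $\Omega$ of \emph{tests}. A test consists of some $u_t\in U_t$, some $w_t\in W_t$, and a relation between their labels. By following parents, it determines a path $u_1,\dots,u_t,w_t,\dots,w_1$. The \emph{size} of the instance is $M=\max\{|\Omega|,|U_t|,|W_t|\}$. Depth $1$ is ordinary Label Cover.

An assignment of lists to the variables \emph{covers} a test if one can choose a label from each list on its path so that all $2t-1$ relations hold simultaneously. We call the instance
\begin{enumerate}
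\item \emph{satisfiable} if some assignment of single labels satisfies every relation;
\item \emph{$L$-sound} if every assignment of lists of size at most $L$ covers a random test with probability at most $1/L$;
\item \emph{balanced} if each variable in a level of size $m$ lies on the path of a random test with probability at most $2/m$.
\end{enumerate}

\subsection{The basic $k$-spanner problem and previous work}

A $k$-spanner of an undirected, unweighted graph is a spanning subgraph in which the ends of every original edge are at distance at most $k$~\cite{PS,PU}. The basic $k$-spanner problem asks for one with the fewest edges. Let $\gamma(n,k)$ be the maximum of $|E|/n$ over $n$-vertex graphs of girth greater than $k+1$. On a connected input the greedy algorithm of Alth\"ofer et al.~\cite{ADDJS} has ratio at most $2\gamma(n,k)$. The standard Moore bound gives
\begin{equation}\label{eq:moore}
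\gamma(n,k)\le n^{2/k}+1,
\end{equation}
and the graphs of Lazebnik, Ustimenko and Woldar~\cite{LUW} give $\gamma(n,k)=\Omega(n^{4/(3k)})$. Better algorithms are known for very small stretch. The ratio is $O(\log n)$ for $k=2$~\cite{KP}, and $\tilde O(n^{1/3})$ for $k=3$~\cite{BBMRY} and $k=4$~\cite{DZ}.

Kortsarz~\cite{Kor} proved hardness $\Omega(\log n)/k$. Elkin and Peleg~\cite{EP} reduced Min-Rep with large supergirth to basic $k$-spanner, and Dinitz, Kortsarz and Raz~\cite{DKR} proved that this restriction of Min-Rep is hard. They concluded that for constant $\epsilon>0$ and $3\le k\le\log^{1-2\epsilon}n$ there is no $2^{(\log^{1-\epsilon}n)/k}$-approximation unless $NP\subseteq BPTIME(2^{polylog(n)})$. To our knowledge this has remained the best lower bound.

\subsection{Our results}

Logarithms are in base $2$. The stretch $k=k(n)$ is any integer function computable in time $O(n)$. Algorithms may be randomized, and approximation guarantees are meant to hold for all large $n$. There are constants $c,C>0$ for which the following hold.

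\begin{theorem}\label{thm:main}
Let $k\ge C\log\log n$.
\begin{enumerate}
\item[(a)] Unless $NP\subseteq P/poly$, no polynomial-time algorithm approximates basic $k$-spanner within $c\cdot\gamma(n,k)$.
\item[(b)] Unless $NP\subseteq BPP$, no polynomial-time algorithm approximates it within $c\cdot n^{4/(3k)}$.
\end{enumerate}
\end{theorem}

Part (a) determines the approximability up to a constant factor. There is no upper restriction on $k$, although the statement becomes empty once $\gamma(n,k)<1/c$. Nonuniformity is used only to hand the reduction an extremal graph.

\begin{theorem}\label{thm:small}
Let $C\le k\le C\log\log n$. Unless $NP\subseteq BPP$, no polynomial-time algorithm approximates basic $k$-spanner within $2^{c(\log n)^{1-C/k}/k}$.
\end{theorem}

Whenever $k\to\infty$, Theorems~\ref{thm:main}(b) and~\ref{thm:small} give a larger factor than~\cite{DKR} under a weaker assumption. For a large constant $k$, Theorem~\ref{thm:small} has the weaker assumption but a smaller factor.

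Gap-ETH~\cite{Din,MR} states that for some $\epsilon,\delta>0$, no randomized algorithm with running time $2^{\delta s}$ distinguishes satisfiable 3CNF formulas with $s$ clauses from those in which at most $(1-\epsilon)s$ clauses can be satisfied. Its nonuniform version says the same about circuits of size $2^{\delta s}$. In the next theorem $c$ and $C$ depend on $\epsilon$ and $\delta$.

\begin{theorem}\label{thm:eth}
Let $a\ge2$ be a constant and let $k\ge C\log a$. Under Gap-ETH, no algorithm with running time $O(n^a)$ approximates basic $k$-spanner within $c\cdot n^{4/(3k)}$. Under nonuniform Gap-ETH, none approximates it within $c\cdot\gamma(n,k)$.
\end{theorem}

Thus under nonuniform Gap-ETH greedy is optimal in polynomial time for \emph{every} $k\to\infty$. Some lower restriction on $k$ is necessary, since $\gamma(n,3)$ and $\gamma(n,4)$ are $\Theta(\sqrt n)$ and the algorithms of~\cite{BBMRY,DZ} do better. We do not prove polynomial hardness for one fixed $k$ against all polynomial running times, and we do not improve~\cite{DKR} for $3\le k<C$.

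\subsection{The losses in \cite{DKR}}

Three features limit the earlier reduction. First, its gap comes from parallel repetition, which takes quasi-polynomial time. The polynomial-time reductions to Label Cover that we know of give only polylogarithmic gaps~\cite{DS}. Second, it obtains girth by subsampling the Label Cover graph. This limits the gap to roughly the $k$-th root of the original degree, far below the extremal density. Third, each copy of a variable is attached to the rest of the graph by a private path of length about $k/2$. This costs a factor $k$, which is more than the entire gap when $k$ is close to $\log n$.

\subsection{Some remarks on our techniques}

The path that spans an edge may have $k$ edges, so it can check many relations in sequence. This suggests starting from a PCP with more than two queries. For such PCPs, algebraic composition gives very small error in polynomial size~\cite{RS,AS,DFKRS,DHK}. The obstacle is that a path, on passing through an edge shared by many tests, forgets the answers it has seen. We observe that in a composed PCP the query of level $j$ must not reveal the query of level $j-1$, but may reveal the query of level $j-2$. The even levels therefore form one chain and the odd levels another, and the two chains meet at the innermost test. The result is a nested instance.

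The algebraic ingredients are not new. The recursion follows Dinur et al.~\cite{DFKRS}. Our way of keeping errors additive over many levels is in the spirit of the distributional soundness of Dinur, Harsha and Kindler~\cite{DHK}. The zero test is that of~\cite{BS}, with the quotients merged into one polynomial as in~\cite{ABSSW}, and dividing out known values is familiar from~\cite{BGKS}. Layered versions of Label Cover appear in~\cite{DGKR}.

We then turn a nested instance into a butterfly-like network in which \emph{every} input-output pair represents a test. Because all pairs are usable, any given graph of large girth can be attached to a grid of such networks. Its edges play the role of the superedges in~\cite{EP,DKR}, and we keep the idea of joining them to the label vertices by long paths. We merge these paths into trees, which removes the factor $k$.

\section{Decoding Lemma for lists}

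We use the line-point test~\cite{AS} in the form proved by Harsha, Kumar, Saptharishi and Sudan. Degree always means total degree.

\begin{theorem}[\cite{HKSS}]\label{thm:ldt}
There is a constant $\tau_0\in(0,1]$ with the following property. Let $\epsilon>\epsilon_0>(D/q)^{\tau_0}$ and $f:\F_q^m\to\F_q$. Assign a polynomial of degree at most $D$ to each line, and suppose that on a random line it agrees with $f$ at a random point with probability at least $\epsilon$. Then some $m$-variate polynomial of degree at most $D$ agrees with $f$ on at least an $\epsilon-\epsilon_0$ fraction of $\F_q^m$.
\end{theorem}

Let $L$ be a large integer, and fix a prime $q\in[L^{\lceil20/\tau_0\rceil},2L^{\lceil20/\tau_0\rceil}]$. Write $\F=\F_q$ and let $D\le L$. Suppose that each $p\in\F^m$ has a list $T(p)\subseteq\F$ of size at most $L$. The \emph{weight} of a polynomial $\Phi$ is $\wt(\Phi)=\Pr_p[\Phi(p)\in T(p)]$. Let $\cD$ be the set of polynomials of degree at most $D$ and weight at least $L^{-4}$.

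\begin{lemma}\label{lem:johnson}
$|\cD|<2L^5$ and $\sum_{\Phi\in\cD}\wt(\Phi)\le2L$.
\end{lemma}
\begin{proof}
Two distinct members of $\cD$ agree on at most a $D/q$ fraction of the points. By inclusion-exclusion, any $K\le2L^5$ members have total weight at most $L+K^2D/q<2L$. On the other hand, $2L^5$ members would have total weight at least $2L$.
\end{proof}

Given a curve $A:\F\to\F^m$ of degree at most $4$ and directions $b=(b',b'')\in(\F^m)^2$, define
\[
\pi_{A,b}(z)=A(z_1)+z_2b'+z_3b''.
\]
Below, $b$ is uniform, and $z$ is independent of $b$ and uniform in $\F\times\F^*\times\F$. Since $z_2\ne0$, the point $\pi_{A,b}(z)$ is uniform for every fixed $A$. Call a trivariate polynomial $h$ \emph{stray} at $(b,z)$ if $h(z)\in T(\pi_{A,b}(z))$, but $h\neq\Phi\circ\pi_{A,b}$ for all $\Phi\in\cD$.

\begin{lemma}\label{lem:stray}
For every fixed $A$,
\[
\mathbb E_b\Big[\max_{\deg h\le D}\ \Pr_z[h\text{ is stray at }(b,z)]\Big]\le4L^{-3}.
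\]
\end{lemma}
\begin{proof}
Let $h_b$ attain the maximum, and put $T^*(p)=T(p)\setminus\{\Phi(p):\Phi\in\cD\}$. If $h_b$ differs from every $\Phi\circ\pi_{A,b}$ with $\Phi\in\cD$, then it agrees with one of them at $z$ with probability at most $2L^5\cdot4D/(q-1)$. It remains to bound the probability that $h_b(z)\in T^*(\pi_{A,b}(z))$.

For $i\le L$, let $f_i(p)$ be the $i$-th element of $T^*(p)$, or $p_1^{D+1}$ if there is no such element. A polynomial of degree at most $D$ lands in $T^*$ on less than an $L^{-4}$ fraction of the points, whether or not it belongs to $\cD$. So it agrees with $f_i$ on less than an $L^{-4}+(D+1)/q\le2L^{-4}$ fraction. By Theorem~\ref{thm:ldt} with $\epsilon_0=L^{-4}$, the best polynomial on a random line agrees with $f_i$ on an expected fraction less than $3L^{-4}$.

Fix $z_1,z_2$. Conditioned on $b''\ne0$, the map $z_3\mapsto\pi_{A,b}(z)$ is a uniformly random line, and $h_b$ has degree at most $D$ on it. Hence $h_b(z)=f_i(\pi_{A,b}(z))$ with probability at most $3L^{-4}+1/q$. The total is at most $L(3L^{-4}+1/q)+8L^6/(q-1)\le4L^{-3}$.
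\end{proof}

\section{Nested Label Cover and layered networks with large gap}

\subsection{The nested instance}

Let $\varphi$ be a 3CNF formula of size at most $s$. The construction has an even number $\ell\ge2$ of rounds and an integer parameter $\mu\ge2$. For a large constant $C_1$ we assume
\begin{equation}\label{eq:params}
\mu^\ell\ge\log L\ge C_1(\mu\ell+\log\log s).
\end{equation}

\paragraph{A five-point check.}
Let $\theta=\lceil L^{1/4}\rceil$, $I=\{0,\dots,\theta-1\}$, $m=\lceil\log s/\log\theta\rceil$ and $m'=3m+3$. Identify the variables of $\varphi$ with points of $I^m$. Write $x\in\F^{m'}$ as $(u_1,u_2,u_3,\beta_1,\beta_2,\beta_3)$, with $u_i\in\F^m$ and $\beta_i\in\F$. A clause is described by the $x$ that lists its variables $u_i$ and their satisfying values $\beta_i\in\{0,1\}$. Let $\hat\varphi$ be the polynomial of individual degree less than $\theta$ that is $1$ on the clauses and $0$ on the rest of $I^{m'}$. Let $\van(x)\in\F^{m'}$ have coordinates $\prod_{i\in I}(x_j-i)$. Define five points of $\F^{2m'}$:
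\[
a_i=(u_i,0,\dots,0)\quad(i=1,2,3),\qquad a_4=(x,\van(x)),\qquad a_5=(x,0).
\]
Values $v_1,\dots,v_5$ \emph{pass at $x$} if $\hat\varphi(x)\prod_{i=1}^3(v_i-\beta_i)=v_4-v_5$. A polynomial $\Phi$ passes at $x$ if the values $\Phi(a_i)$ do. Put $d_0=2m'\theta$. By~\eqref{eq:params}, $d_0\le\sqrt L$.

\begin{lemma}\label{lem:five}
If $\varphi$ is satisfiable, then some $\Phi_0$ of degree at most $d_0$ passes at every $x$. Otherwise every $\Phi$ of degree at most $L$ passes at a random $x$ with probability at most $L^2/q$.
\end{lemma}
\begin{proof}
Extend a satisfying assignment to a polynomial $\chi$ of individual degree less than $\theta$. Then $\hat\varphi(x)\prod_i(\chi(u_i)-\beta_i)$ has degree at most $d_0$ and vanishes on $I^{m'}$. By polynomial division it equals $\sum_j\van(x)_j\Psi_j(x)$ with $\deg\Psi_j\le d_0-\theta$. Take $\Phi_0(x,y)=\chi(u_1)+\sum_jy_j\Psi_j(x)$.

For a fixed $\Phi$ of degree at most $L$, the check is an equation of degree at most $L^2$ in $x$. Suppose that it holds identically. On $I^{m'}$ we have $a_4=a_5$, so every clause has some $i$ with $\Phi(u_i,0,\dots,0)=\beta_i$. Setting $u$ to true exactly when $\Phi(u,0,\dots,0)=1$ then satisfies $\varphi$.
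\end{proof}

\paragraph{Reducing the degree.}
For $0\le j<\ell$ let $B_j=\lceil(4d_j+1)^{1/\mu}\rceil$ and $d_{j+1}=3\mu B_j$. Let $\zeta(X)=\prod_{i=1}^5(X-i)$. A trivariate polynomial $h$ of degree at most $4d_j$ can be written as
\[
h(z)=V(z_1)+\zeta(z_1)h_1(z)+z_2h_2(z)+z_3h_3(z),
\]
where $\deg h_i\le4d_j$, and $V$ is the polynomial of degree at most $4$ with $V(i)=h(i,0,0)$ for $1\le i\le5$. Fix one such decomposition for each $h$. Let $\sigma_j(z)\in\F^{3\mu}$ list the powers $z_i^{B_j^e}$ for $1\le i\le3$ and $0\le e<\mu$, starting with $z_1$. Writing exponents in base $B_j$ gives polynomials $Q_i$ of individual degree less than $B_j$ with $Q_i\circ\sigma_j=h_i$. For $w\in\F^{3\mu}$ and $y\in\F^3$ define
\[
\Enc_j(h)(w,y)=V(w_1)+\sum_{i=1}^3y_iQ_i(w),\qquad
\psi_j(z)=\big(\sigma_j(z),\,(\zeta(z_1),z_2,z_3)\big).
\]
Then $\Enc_j(h)$ has degree at most $d_{j+1}$, and $\Enc_j(h)\circ\psi_j=h$.

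The soundness proof uses the larger degree bounds $D_\ell=4d_\ell$ and $D_j=5B_j^{\mu-1}D_{j+1}$. If $\deg\Phi\le D_{j+1}$ then $\deg(\Phi\circ\psi_j)\le D_j$.

\begin{lemma}\label{lem:degrees}
$d_\ell\le400\mu^2$, and $4\le D_j\le L$ for all $j$.
\end{lemma}
\begin{proof}
We have $B_j\le2(5d_j)^{1/\mu}$, so $d_{j+1}\le14\mu\,d_j^{1/\mu}$. Thus $d_\ell\le(14\mu)^2d_0^{1/\mu^\ell}\le400\mu^2$. Also
\[
\frac{D_j}{d_j}=\frac{15\mu B_j^\mu}{d_j}\cdot\frac{D_{j+1}}{d_{j+1}}\le2^{5\mu}\,\frac{D_{j+1}}{d_{j+1}}.
\]
Hence $4\le D_j\le D_0\le4\cdot2^{5\mu\ell}d_0\le L$, by~\eqref{eq:params}.
\end{proof}

\paragraph{Tests, variables and relations.}
A test consists of a uniform $x\in\F^{m'}$ and independent uniform pairs $(b^{(j)},z^{(j)})$ for $0\le j\le\ell$. The directions $b^{(j)}$ lie in $\F^{2m'}$ when $j=0$ and in $\F^{3\mu+3}$ otherwise. Let $A_0$ be the curve of degree at most $4$ with $A_0(i)=a_i$ for $1\le i\le5$. For $j\ge1$, let $A_j$ be the constant curve with value $\psi_{j-1}(z^{(j-1)})$. Put
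\[
\pi_j=\pi_{A_j,b^{(j)}},\qquad p^{(j)}=\pi_j(z^{(j)}),
\]
and write $p^{(j)}=(w^{(j)},y^{(j)})$ for $j\ge1$. Define the histories
\[
\kappa_0=\emptyset,\qquad\kappa_1=(x,b^{(0)}),\qquad\kappa_{j+1}=(\kappa_j,z^{(j-1)},b^{(j)})\quad(1\le j\le\ell).
\]
Thus $\kappa_{j+1}$ determines $\pi_j$ but is independent of $z^{(j)}$. Moreover, $p^{(j)}$ is uniform given all choices made before $b^{(j)}$.

The path of the test consists of the following variables.
\begin{itemize}
\item $P_j=(\kappa_j,p^{(j)})$ for $0\le j\le\ell$. Its label is an element $\alpha_j\in\F$.
\item $X_j=(\kappa_j,w^{(j)})$ for $1\le j\le\ell$. Its label is a pair $(V,v)$, where $V$ is a univariate polynomial of degree at most $4$ and $v\in\F^3$.
\item $K_j=\kappa_j$ for $1\le j\le\ell$. Its label is a univariate polynomial $V_j$ of degree at most $4$.
\item $K_{\ell+1}=\kappa_{\ell+1}$. Its label is a trivariate polynomial $h$ of degree at most $D_\ell$. We write $V_{\ell+1}$ for the polynomial of degree at most $4$ with $V_{\ell+1}(i)=h(i,0,0)$ for $1\le i\le5$.
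\end{itemize}
We view all these label sets as subsets of one alphabet. Starting from the middle of the path, the two sides are
\begin{align*}
&P_\ell,\ X_\ell,\ K_\ell,\ P_{\ell-2},\ X_{\ell-2},\ K_{\ell-2},\ \dots,\ K_2,\ P_0,\\
&K_{\ell+1},\ P_{\ell-1},\ X_{\ell-1},\ K_{\ell-1},\ P_{\ell-3},\ \dots,\ P_1,\ X_1,\ K_1.
\end{align*}
Both have $3\ell/2+1$ variables. Each variable determines the next one in its row, which is its parent; in particular, $\kappa_{j+2}$ determines $P_j$. Each variable is uniform in its level, so the instance is balanced. The relations are these.
\begin{itemize}
\item Between $P_\ell$ and $K_{\ell+1}$ (the relation of the test): $h(z^{(\ell)})=\alpha_\ell$.
\item Between $P_j$ and $X_j$: $\alpha_j=V(w^{(j)}_1)+\langle y^{(j)},v\rangle$.
\item Between $X_j$ and $K_j$: $V=V_j$. For $j=1$ we also require that $V_1(1),\dots,V_1(5)$ pass at $x$.
\item Between $K_{j+2}$ and $P_j$: $V_{j+2}(1)=\alpha_j$.
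\end{itemize}

\begin{lemma}\label{lem:complete}
If $\varphi$ is satisfiable then so is the instance.
\end{lemma}
\begin{proof}
Start with $\Phi_0$ from Lemma~\ref{lem:five}, and define $\Phi_{j+1}=\Enc_j(\Phi_j\circ\pi_j)$. Then $\Phi_j$ has degree at most $d_j$ and depends only on $\kappa_j$. Label $P_j$ with $\Phi_j(p^{(j)})$, and $K_{\ell+1}$ with $\Phi_\ell\circ\pi_\ell$. If $V,Q_1,Q_2,Q_3$ are the parts of $\Phi_j$, label $K_j$ with $V$ and $X_j$ with $(V,(Q_i(w^{(j)}))_i)$. For $0\le j\le\ell$ we get $V_{j+1}(i)=\Phi_j(A_j(i))$. In particular $V_1(i)=\Phi_0(a_i)$, and
\[
V_{j+2}(1)=\Phi_{j+1}(\psi_j(z^{(j)}))=\Phi_j(p^{(j)}).
\]
The remaining relations hold by definition.
\end{proof}

\begin{lemma}\label{lem:sound}
If $\varphi$ is unsatisfiable then the instance is $L$-sound.
\end{lemma}
\begin{proof}
Fix lists $\cL(\cdot)$ of size at most $L$, discarding labels of the wrong type. For each $\kappa_j$ with $j\le\ell$, let $\cD(\kappa_j)$ be the set $\cD$ of Section~2 for the lists $T(p)=\cL(\kappa_j,p)$ and the degree bound $D_j$. ``Stray in round $j$'' refers to these lists, the curve $A_j$, and the pair $(b^{(j)},z^{(j)})$. We consider four kinds of bad events.

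\emph{Event $E_\ell$:} some $h\in\cL(K_{\ell+1})$ is stray in round $\ell$. The list does not depend on $z^{(\ell)}$, so Lemma~\ref{lem:stray} bounds the probability by $4L^{-2}$.

\emph{Event $E_j$, for $0\le j<\ell$:} some $\Phi'\in\cD(\kappa_{j+1})$ has $\Phi'(p^{(j+1)})\in\cL(P_{j+1})$, and $\Phi'\circ\psi_j$ is stray in round $j$. Given $\kappa_{j+1}$, the choices $p^{(j+1)}$ and $z^{(j)}$ are independent and uniform. So the conditional probability is at most
\[
\sum_{\Phi'\in\cD(\kappa_{j+1})}\wt(\Phi')\cdot\max_{\deg h\le D_j}\Pr_{z^{(j)}}[h\text{ is stray in round }j].
\]
By Lemmas~\ref{lem:johnson} and~\ref{lem:stray}, $\Pr[E_j]\le8L^{-2}$.

\emph{Event $E'_j$, for $1\le j\le\ell$:} there are $\Phi\in\cD(\kappa_j)$ and $(V,v)\in\cL(X_j)$, with $V\in\cL(K_j)$, such that
\[
\Phi(p^{(j)})=V(w^{(j)}_1)+\langle y^{(j)},v\rangle,
\]
although $\Phi(w,0)$ and $V(w_1)$ are distinct polynomials in $w$. One possibility is that these two polynomials, whose candidates are fixed by $\kappa_j$, agree at the uniform point $w^{(j)}$. Otherwise $\Phi(w^{(j)},y)$ and $V(w_1^{(j)})+\langle y,v\rangle$ are distinct polynomials in $y$, whose candidates are fixed by $X_j$, and they agree at the uniform point $y^{(j)}$. Each case has at most $2L^6$ candidate pairs, so $\Pr[E_j']\le4L^7/q\le L^{-2}$.

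\emph{Event $E''$:} some $\Phi\in\cD(\kappa_0)$ passes at $x$. By Lemma~\ref{lem:five}, $\Pr[E'']\le2L^7/q\le L^{-2}$.

The total probability is at most $9(\ell+1)L^{-2}\le1/L$. Suppose that no bad event occurs and that the test is covered, and fix labels that cover it. We show by downward induction on $j$ that
\begin{equation}\label{eq:induct}
\text{some }\Phi\in\cD(\kappa_j)\text{ has }\Phi(p^{(j)})=\alpha_j\text{ and }\Phi(A_j(i))=V_{j+1}(i)\text{ for }1\le i\le5.
\end{equation}
For $j=\ell$, the label $h$ of $K_{\ell+1}$ satisfies $h(z^{(\ell)})=\alpha_\ell\in\cL(P_\ell)$ and is not stray. So $h=\Phi\circ\pi_\ell$ for some $\Phi\in\cD(\kappa_\ell)$, which gives~\eqref{eq:induct}.

Now let $\Phi'$ satisfy~\eqref{eq:induct} for $j+1$, and put $h=\Phi'\circ\psi_j$. Then $\Phi'(p^{(j+1)})=\alpha_{j+1}\in\cL(P_{j+1})$, and
\[
h(z^{(j)})=\Phi'(A_{j+1}(1))=V_{j+2}(1)=\alpha_j\in\cL(P_j).
\]
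Since $E_j$ does not occur, $h=\Phi\circ\pi_j$ for some $\Phi\in\cD(\kappa_j)$, and so $\Phi(p^{(j)})=\alpha_j$. Since $E'_{j+1}$ does not occur, $\Phi'(w,0)=V_{j+1}(w_1)$ identically. For $1\le i\le5$, the point $\psi_j(i,0,0)$ has $w_1=i$ and $y=0$. Hence $\Phi(A_j(i))=h(i,0,0)=V_{j+1}(i)$, which completes the induction.

At $j=0$, \eqref{eq:induct} gives a member of $\cD(\kappa_0)$ that passes at $x$. This is the event $E''$, a contradiction.
\end{proof}

There are at most $q^{O(m+\mu\ell)}$ tests, and $q^m\le q\cdot s^{O(1)}$. The longest label consists of $O(\mu^6)$ field elements. We have proved the following.

\begin{theorem}\label{thm:nested}
Assume~\eqref{eq:params}. A 3CNF formula of size at most $s$ can be mapped to a balanced nested instance with
\[
t=3\ell/2+1,\qquad M\le s^{O(1)}L^{O(\mu\ell)},\qquad L\le S\le L^{O(\mu^6)},
\]
in time polynomial in these bounds. The instance is satisfiable if the formula is, and is $L$-sound otherwise.
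\end{theorem}

\subsection{From nested instances to networks}

An \emph{$(r,Z,S)$-network} is a graph with at most $Z$ vertices and at most $ZS^2$ edges, divided into layers $0,\dots,r$. Each edge joins consecutive layers or lies inside one of the layers $1,\dots,r-1$. Layer $0$ consists of the \emph{inputs} and layer $r$ of the \emph{outputs}; both are called \emph{terminals}. A set of edges \emph{serves} an input-output pair if it contains a path of length $r$ between them. The network is \emph{cheap} if some $5$-spanner with at most $Z$ edges serves all pairs. It is \emph{$\Lambda$-hard} if every set of at most $\Lambda Z$ edges serves at most a $1/\Lambda$ fraction of the pairs.

Take a balanced nested instance with $S\ge2$, and let $L\ge(256t)^2$. Put
\[
\Gamma=tM^2SL,\qquad Z_0=S^{2t}\Gamma^2,\qquad Z=5tZ_0.
\]
For each $(\rho,\tau)\in[\Gamma]^2$ sample a test $f(\rho,\tau)$ independently.

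\begin{lemma}\label{lem:matrix}
If the instance is $L$-sound, then with probability at least $0.99$ the following hold.
\begin{enumerate}
\item[(i)] For all $\rho$ and $u\in U_i$, at most $12\Gamma/|U_i|$ of the tests $f(\rho,\cdot)$ have $u$ on their path. The same holds for columns and right variables.
\item[(ii)] Let each $\rho$ choose lists of size at most $L$ for the left variables, and each $\tau$ for the right variables. For all such choices, at most $6\Gamma^2/L$ pairs $(\rho,\tau)$ have $f(\rho,\tau)$ covered by the lists of $\rho$ and $\tau$.
\end{enumerate}
\end{lemma}
\begin{proof}
A sum $X$ of independent indicators satisfies $\Pr[X\ge R]\le2^{-R}$ for $R\ge6\,\mathbb EX$. So (i) fails with probability at most $2tM\Gamma\cdot2^{-12\Gamma/M}$. In (ii) there are at most $2^{2tMS\Gamma}$ choices of lists, and each violates the claim with probability at most $2^{-6\Gamma^2/L}$. The two failure probabilities sum to less than $0.01$.
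\end{proof}

We describe the left half of the network. For $1\le i\le t$, let $c_i$ be the largest integer with $2^{c_i}\le S^{t-i}\Gamma/|U_i|$, and put $c_{t+1}=0$. Then $c_1\ge\dots\ge c_{t+1}$. An input is a triple $(\xi,\rho,\sigma)\in[S]^t\times[\Gamma]\times\{0,1\}^{c_1}$. An output is a triple $(\eta,\tau,\sigma')$, defined in the same way from the right variables. A subscript ${\le}i$ denotes a prefix.

A \emph{port} of level $i$ is a tuple $(u,\xi,\rho,\sigma_{\le c_{i+1}},\eta_{\le i})$ with $u\in U_i$. It consists of one vertex for each label and a hub adjacent to all of these vertices. It lies in layer $i$.

A \emph{link} of level $i$ is a tuple $(u,\xi,\rho,\sigma_{\le c_i},\eta_{\le i})$ with $u\in U_i$. For $i\ge2$ it joins the ports
\[
(\bar u,\xi,\rho,\sigma_{\le c_i},\eta_{\le i-1})\qquad\text{and}\qquad(u,\xi,\rho,\sigma_{\le c_{i+1}},\eta_{\le i}),
\]
where $\bar u$ is the parent of $u$. It has one edge for each pair of labels in the relation between $\bar u$ and $u$. For $i=1$ it joins the input $(\xi,\rho,\sigma)$ to every label vertex of the second port.

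The right half is symmetric, with level $i$ in layer $2t+1-i$. Finally, every $(\xi,\rho,\eta,\tau)$ has a \emph{central link}. If $f(\rho,\tau)$ is a test on $u$ and $w$, this link joins the level-$t$ ports $(u,\xi,\rho,\eta)$ and $(w,\eta,\tau,\xi)$ according to the relation of that test.

\begin{theorem}\label{thm:network}
This graph is a $(2t+1,Z,S)$-network. If the instance is satisfiable, the network is cheap. If the instance is $L$-sound, the network is $L^{1/4}$-hard with probability at least $0.99$.
\end{theorem}
\begin{proof}
There are $Z_0$ central links. The number of left links of level $i$ is $|U_i|S^{t+i}\Gamma2^{c_i}$, which lies in $(Z_0/2,Z_0]$. The number of left ports of level $i$ is $|U_i|S^{t+i}\Gamma2^{c_{i+1}}\le Z_0/S$, and there are at most $Z_0/S$ inputs. The right half is the same. The bounds on vertices and edges follow.

A path of length $2t+1$ from $(\xi,\rho,\sigma)$ to $(\eta,\tau,\sigma')$ advances one layer at each step, so it avoids the hubs. It keeps $(\xi,\rho)$ fixed in the left half and $(\eta,\tau)$ fixed in the right half. It therefore uses the central link $(\xi,\rho,\eta,\tau)$, and this determines all its other links. Call this sequence of links the \emph{route} of the pair. Every pair has a route, and its variables form the path of the test $f(\rho,\tau)$.

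Given a satisfying labeling, take all hub edges, and take the edge of each link that matches the labeling. These are at most $2tZ_0+(2t+1)Z_0\le Z$ edges, and they serve all pairs. Any other edge of a link is spanned through the hubs by a path of length at most $5$.

Now assume the conclusions of Lemma~\ref{lem:matrix}. Let $\Lambda=L^{1/4}$ and let $F$ be a set of at most $\Lambda Z$ edges. The \emph{list} of a link of level $i$ consists of the labels, at its level-$i$ port, that are touched by edges of $F$ in that link. At most $|F|/L$ links have lists longer than $L$. By (i), the route of a random pair uses a given left link with probability at most $12/(|U_i|S^{t+i}\Gamma2^{c_i})\le24/Z_0$, and similarly on the right. So at most a $120t\Lambda/L$ fraction of the routes meet a long list.

Replace the long lists by empty ones, and fix $\xi,\eta,\sigma,\sigma'$. A left link is now determined by its variable and $\rho$, and a right link by its variable and $\tau$. If $F$ serves a pair whose route meets no long list, then these lists cover $f(\rho,\tau)$. By (ii) this happens for at most a $6/L$ fraction of the pairs. In total, $F$ serves at most a $126t\Lambda/L\le1/\Lambda$ fraction.
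\end{proof}

\section{Hardness of basic $k$-spanner}

We are given an $(r,Z,S)$-network with $r\ge3$, a number $\Lambda$ with $16\le\Lambda\le S$, and a stretch $k\ge\max\{k_0,200r\}$, where $k_0$ is a large constant. We are also given a \emph{host} graph with $N\ge Z^2$ vertices, $\gamma N$ edges and girth greater than $k+1$. Here $\gamma$ is an integer and $N$ is large. Define
\begin{equation}\label{eq:gap}
g=\min\Big\{\Lambda,\ \frac{\gamma\log\Lambda}{256\log S}\Big\},
\end{equation}
and assume that $g\ge1$. In particular $\gamma\ge256$. We build a spanner instance with gap $\Omega(g)$.

\paragraph{Preparing the host.}
Split each vertex of degree $d$ into $\lceil d/(2\gamma)\rceil$ vertices of degree at most $2\gamma$. This gives at most $2N$ vertices and does not decrease the girth. Then repeatedly delete vertices of degree at most $2$, losing at most $4N$ edges, and call the result $H$. Let every vertex mark three of its edges. The marked edges form a subgraph $H_0$ of minimum degree at least $3$. The unmarked edges are called \emph{demands}, and there are at least $(\gamma-10)N\ge\gamma N/2$ of them.

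Let $J=\lceil\log k\rceil$ and $R=J(J+1)$.

\begin{lemma}\label{lem:forest}
We can construct a rooted forest with $O(N)$ vertices and at most $2N/k$ trees such that its leaves are the vertices of $H$, every leaf has depth $R$, and two leaves of the same tree are at least as far apart in the tree as in $H_0$.
\end{lemma}
\begin{proof}
Let $Y_0=V(H)$. For $1\le i\le J$, let $Y_i$ be a maximal subset of $Y_{i-1}$ with pairwise distances greater than $2i$ in $H_0$. The balls of radius $i$ around its members are disjoint. By the girth and degree conditions each has at least $2^i$ vertices, so $|Y_i|\le2N/2^i$.

Create a node $(v,i)$ for each $v\in Y_i$. Join $(v,i-1)$ to $(v',i)$ by a new path of length $2i$, where $v'$ is a member of $Y_i$ nearest to $v$ in $H_0$. By maximality, $v'$ is within distance $2i$ of $v$, which gives the claim about distances. The depth is $\sum_{i\le J}2i=R$, the number of roots is $|Y_J|\le2N/k$, and the number of edges is $\sum_i2i|Y_{i-1}|=O(N)$.
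\end{proof}

Take a left copy and a right copy of this forest. Orient each demand $uv$ arbitrarily, and add it as an edge from the left leaf $u$ to the right leaf $v$. Call this graph $T$. By Lemma~\ref{lem:forest}, a path between two leaves of $T$ gives a walk in $H$ that is no longer and uses the same demands. Consequently,
\begin{equation}\label{eq:girth}
\text{no path of length at most $k$ in $T-e$ joins the ends of a demand $e$.}
\end{equation}

\paragraph{Distributing the demands.}
Let $B=\lfloor\sqrt{N/Z}\rfloor\ge N^{1/4}/2$. Give every tree an independent random color in $[B]$. The \emph{cell} of a demand is the pair formed by the colors of its left and right trees. A tree is \emph{near} a demand $uv$ if it has a leaf within distance $2R+r+1$ of $u$ or $v$ in $H$. The demand is \emph{clean} if any two trees that are near it and lie on the same side have different colors. Put $\lambda=\lceil\gamma Z/8\rceil$, and call a cell \emph{full} if it has at least $\lambda$ clean demands.

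\begin{lemma}\label{lem:cells}
Two clean demands in the same cell have no tree in common. With probability at least $3/5$, at least $B^2/44$ cells are full.
\end{lemma}
\begin{proof}
Since $4R+1\le k$, \eqref{eq:girth} shows that two demands cannot share both trees. If they share one, then their other two trees are distinct and are near both demands. Cleanness then puts the demands in different cells.

By~\eqref{eq:moore}, $2\gamma\le(\gamma-1)^2\le N^{4/k}$. Also $2R+r+2\le k/100$. So on each side at most $2(2\gamma)^{k/100}\le2N^{0.04}$ trees are near a given demand. The demand fails to be clean with probability at most $4N^{0.08}/B\le1/10$.

Let the number of demands be $\nu B^2$, so that $\nu\ge\gamma Z/2$. Call a demand \emph{crowded} if its cell contains more than $10\nu$ demands that share no tree with it. The expected number of such demands is at most $\nu$, so a demand is crowded with probability at most $1/10$. By Markov's inequality, with probability at least $3/5$ at least half of all demands are clean and not crowded.

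Each cell has at most $10\nu+1\le11\nu$ of these demands. Cells with fewer than $\nu/4$ of them account for at most $\nu B^2/4$ in total. So at least $B^2/44$ cells have at least $\nu/4\ge\gamma Z/8$ of them, and these cells are full.
\end{proof}

\paragraph{The spanner instance.}
Select exactly $\lambda$ clean demands in each full cell, and delete all other demands from $T$. Give every cell $(i,j)$ a copy of the network. Identify corresponding inputs of all copies in row $i$, and corresponding outputs of all copies in column $j$. Different copies have no edge in common.

Let $a=\lfloor(k-r)/2\rfloor$ and $a'=\lceil(k-r)/2\rceil$. Each left tree of color $i$ independently picks a uniform input of row $i$, and its root is joined to that input by a new path of length $a-R$. Each right tree of color $j$ likewise picks an output of column $j$, with a path of length $a'-R$. We call these paths \emph{stems}. The resulting graph is $G$. Each selected demand now has a \emph{terminal pair}, namely the input and output picked by its two trees.

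\begin{lemma}\label{lem:canonical}
Let $e$ be a selected demand. Every $k$-spanner of $G$ either contains $e$ or serves the terminal pair of $e$ inside the network of its cell.
\end{lemma}
\begin{proof}
Let $e=uv$, and let $P$ be a simple path from $u$ to $v$ of length at most $k$ that avoids $e$. By~\eqref{eq:girth}, $P$ visits a terminal. Let $x$ and $y$ be its first and last terminals, which may be equal. Let $u'$ be the last leaf before $x$, and let $v'$ be the first leaf after $y$.

The parts from $u'$ to $x$ and from $y$ to $v'$ each run through one tree and its stem, and have length $a$ or $a'$. The two trees are distinct because $P$ is simple. The other three parts of $P$ have total length at most $k-2a\le r+1$. The part from $x$ to $y$ cannot enter a stem, since it would have to reach a leaf before returning, and $a>r+1$. So it uses only network edges.

Suppose that $x$ and $y$ are both inputs. The part between them is shorter than $2r$, so it visits no output and stays in one row. The trees of $u'$ and $v'$ then have the same color. Both are left trees, and both are near $e$. This contradicts cleanness. The same argument applies if $x$ and $y$ are both outputs.

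So one of $x,y$ is an input and the other is an output. The two parts through stems have total length $a+a'=k-r$, and the part from $x$ to $y$ has length at least $r$. Hence $u'=u$, $v'=v$, and that part has length exactly $r$. It has no terminal in its interior, so it lies in a single copy of the network. This is the copy in the row of $x$ and the column of $y$, which is the cell of $e$.
\end{proof}

\begin{lemma}\label{lem:yes}
$G$ has $O(N)$ vertices. If the network is cheap, then $G$ has a $k$-spanner with $O(N)$ edges.
\end{lemma}
\begin{proof}
The forests and stems have $O(N)$ vertices and edges by Lemma~\ref{lem:forest}. The networks have at most $B^2Z\le N$ vertices. Take the forests, the stems, and in every network a $5$-spanner with at most $Z$ edges that serves all pairs. Each selected demand is spanned by a path of length $a+r+a'=k$.
\end{proof}

\begin{lemma}\label{lem:no}
If the network is $\Lambda$-hard, then with probability at least $1/2$ every $k$-spanner of $G$ has $\Omega(gN)$ edges.
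\end{lemma}
\begin{proof}
Fix a coloring with at least $B^2/44$ full cells, and consider one full cell. By Lemma~\ref{lem:cells}, the terminal pairs of its $\lambda$ selected demands are independent and uniform. A fixed set of at most $gZ\le\Lambda Z$ network edges serves at least $\lambda/2$ of them with probability at most
\[
2^\lambda\Lambda^{-\lambda/2}\le\Lambda^{-\lambda/4}.
\]
By~\eqref{eq:gap}, the number of such sets is at most
\[
(eS^2/g)^{gZ}\le S^{4gZ}\le\Lambda^{\gamma Z/64}\le\Lambda^{\lambda/8}.
\]
So, except with probability $\Lambda^{-\lambda/8}\le16^{-4}$, none of them serves $\lambda/2$ of the pairs. By Markov's inequality, with probability at least $0.99$ this holds in at least half of the full cells.

In each such cell, Lemma~\ref{lem:canonical} forces a $k$-spanner to contain either more than $gZ$ network edges or at least $\lambda/2\ge gZ$ demands. Summing over the cells gives at least $gZB^2/88=\Omega(gN)$ edges. The overall probability is at least $\frac35\cdot0.99>\frac12$.
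\end{proof}

Given a target size $n$, we take $N=\lfloor n/C_2\rfloor$, where the constant $C_2$ is large enough that $G$ has at most $n$ vertices. We pad $G$ to exactly $n$ vertices and connect it with fewer than $n$ bridges. Bridges do not help to span any other edge. The two cases then have optimum $O(n)$ and $\Omega(gn)$. With Theorem~\ref{thm:network}, and a constant number of repetitions, we obtain the following.

\begin{theorem}\label{thm:reduction}
There is a constant $c_1>0$ with the following property. Take a balanced nested instance and a host that meet the conditions above, with $r=2t+1$ and $\Lambda=L^{1/4}$. A $c_1g$-approximation for basic $k$-spanner on connected $n$-vertex graphs distinguishes the satisfiable case from the $L$-sound case with bounded error, using $O(1)$ calls and $n^{O(1)}$ further time.
\end{theorem}

It remains to choose the host and the nested instance. We use two hosts, in each case deleting edges so that $\gamma$ is an integer.

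The \emph{extremal host} is the densest $N$-vertex induced subgraph of a graph attaining $\gamma(n,k)$. By averaging it has $\gamma=\Omega(\gamma(n,k))$. It depends only on $n$ and is supplied as advice.

The \emph{explicit host} comes from~\cite[Theorem 3.2]{LUW}. For odd $k'$ and a prime $p$, that theorem gives a $p$-regular graph of girth at least $k'+5$ with at most $2p^{k'-\lfloor(k'+2)/4\rfloor+1}$ vertices. It is a component of a graph defined by explicit equations, so it can be listed by breadth-first search. For odd $k'\in\{k-3,k-2\}$ it has at most $2p^{3k/4}$ vertices. Take the largest $p$ with $2p^{3k/4}\le N$, and fill the $N$ vertices with as many disjoint copies as fit. This gives $\gamma=\Omega(n^{4/(3k)})$.

Since an approximation ratio is at least $1$ and $c$ is small, we may assume in the proofs below that $\gamma$ exceeds any constant we need.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:small}]
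Let $c_0>0$ be a small constant. Given a formula of size $s$, put $n=\lceil s^{1/c_0}\rceil$ and $k=k(n)$. Choose
\[
\ell=\min\Big\{2\Big\lfloor\frac k{2000}\Big\rfloor,\ 2\Big\lceil\frac{\log\log n}2\Big\rceil\Big\},\qquad
\mu=\big\lceil(\log n)^{1/\ell}\big\rceil,\qquad
\log L=\Big\lfloor\frac{c_0\log n}{\ell\mu^6}\Big\rfloor.
\]
For large $C$ and $n$ we have $8\le\ell\le\log\log n+2$, so $\mu^7=O((\log n)^{7/8})$. Hence~\eqref{eq:params} holds, and $L\ge(256t)^2$. Apply Theorem~\ref{thm:nested}. The resulting network has $r=3\ell+3\le k/200$, and
\[
Z\le s^{O(1)}L^{O(\ell\mu^6)}=n^{O(c_0)}\le\sqrt N.
\]
Since $\log S=O(\mu^6\log\Lambda)$, Theorem~\ref{thm:reduction} applies with
\[
g=\min\{L^{1/4},\ \Omega(\gamma/\mu^6)\}.
\]

Suppose that $k\ge C\log\log n$. Then $\ell\ge\log\log n$, so $\mu=2$ and $\log L=\Theta(\log n/\log\log n)$. By~\eqref{eq:moore}, $\gamma\le L^{1/4}$ if $C$ is large. Thus $g=\Omega(\gamma)$. The extremal host gives Theorem~\ref{thm:main}(a), and the explicit host gives Theorem~\ref{thm:main}(b).

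Suppose that $C\le k\le C\log\log n$, and use the explicit host. We have $\ell\le k$ and $\mu^6\le64(\log n)^{12000/k}$. Therefore
\[
\log L=\Omega\big((\log n)^{1-12000/k}/k\big),
\]
which tends to infinity. Also $\gamma/\mu^6\ge n^{1/k}$ for large $n$. This proves Theorem~\ref{thm:small}.
\end{proof}

For the last theorem we use Dinur's unordered parallel repetition~\cite{Din} in place of Theorem~\ref{thm:nested}.

\begin{proof}[Proof of Theorem~\ref{thm:eth}]
Consider the clause-versus-variable game of a formula with $s$ clauses. In the negative case of Gap-ETH its value is at most $1-\epsilon/3$. By the parallel repetition theorem~\cite{Raz}, its $p$-fold repetition then has value at most $2^{-3\beta p}$, for a constant $\beta=\beta(\epsilon)\in(0,1)$. Take $p=\lceil s/K\rceil$, where $K\ge2$ is an integer chosen below.

Define an instance of depth $1$ by sampling $p$ occurrences of variables in clauses and forgetting their order. The left variable is the multiset of the $p$ clauses, and the right variable is the multiset of the $p$ variables. A label assigns values to the Boolean variables involved, so $S=8^p$ suffices. The relation requires that the left label satisfy its clauses and agree with the right label. There are at most $\binom{3s+p}{p}\le(4eK)^p$ multisets of each kind.

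A satisfiable formula gives a satisfiable instance. In the negative case, every labeling is a strategy for the repeated game. Choosing one label at random from each list shows that lists of size $L=2^{\lfloor\beta p\rfloor}$ cover a test with probability at most $L^22^{-3\beta p}\le1/L$.

To balance the instance, replace a variable of probability $\pi$ in a level of size $m$ by $\lceil\pi m\rceil$ copies, and let each test use uniformly random copies. The level at most doubles, and each copy has probability at most $1/m$. Soundness is preserved, as one sees by fixing a random copy of every variable. The size remains $K^{O(p)}$.

We now have $r=3$, $Z=K^{O(p)}$ and $\log S=O(\log\Lambda)$. Choose $n=K^{C_3p}$, with the constant $C_3$ large enough that $N\ge Z^2$. By~\eqref{eq:moore}, $\gamma\le\Lambda$ once $k$ is a large enough multiple of $\log K$. Then $g=\Omega(\gamma)$, with a constant that does not depend on $K$.

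By Theorem~\ref{thm:reduction}, an $O(n^a)$-time algorithm with either of the stated ratios decides the gap problem in time
\[
n^{a+O(1)}=2^{O(as\log K/K)},
\]
using advice in the case of the extremal host. If $K$ is a large enough multiple of $a^2$, then this bound, and the size of the corresponding circuit, is less than $2^{\delta s}$. The condition on $k$ becomes $k\ge C\log a$.
\end{proof}

\section{Conclusion}

For stretch at least $C\log\log n$, the best polynomial-time approximation ratio for basic $k$-spanner is $\Theta(\gamma(n,k))$ unless $NP\subseteq P/poly$. Under this assumption, finding the ratio explicitly is the same problem as finding the extremal density of graphs of large girth. Under nonuniform Gap-ETH the same is true for every stretch that tends to infinity.

\paragraph{Polynomial hardness for a fixed stretch?}
We have not shown that basic $k$-spanner is NP-hard to approximate within $n^{\Omega(1)}$ for a fixed $k$. By Theorem~\ref{thm:reduction}, it would suffice to prove NP-hardness for balanced nested instances of constant depth, polynomial size and polynomially large $L$. Such instances would give a PCP with a constant number of queries and polynomially small error. That is the polynomial regime of the Sliding Scale Conjecture~\cite{BGLR}, which to our knowledge is open. The threshold $\log\log n$ in Theorem~\ref{thm:main} is the number of rounds our construction needs to make the degree constant. At the other end, we do not know the least $k$ for which greedy is optimal. The known algorithms show only that it is at least $5$.

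\end{document}
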